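\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Lat}{\mathbb L}
\newcommand{\Sph}{\mathbb S}
\newcommand{\esp}{\mathbb E}
\newcommand{\cac}{\mathcal C}
\newcommand{\ch}{\mathcal H}
\newcommand{\cl}{\mathcal L}
\newcommand{\crr}{\mathcal R}
\newcommand{\cs}{\mathcal S}
\newcommand{\ca}{\mathcal A}
\newcommand{\cg}{\mathcal G}
\newcommand{\cy}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\bz}{\boldsymbol{\zeta}}
\newcommand{\ep}{\varepsilon}
\newcommand{\hf}{h_{\mathrm{free}}}
\newcommand{\lb}[1]{\langle #1\rangle}
\newcommand{\nsum}{\mathop{\overline{\sum}}}
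\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dive}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}


\title[Unique ergodicity of a rough Schr\"odinger operator]{Quantum unique ergodicity for the white noise Anderson Hamiltonian on three-dimensional tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Quantum unique ergodicity; Anderson Hamiltonian; white noise; renormalization; rough paths; intrinsic freeness.}

\subjclass[2020]{58J51, 60H25, 60L40, 60B20}

\begin{abstract}
We prove that on every flat torus of dimension three, the renormalized Schr\"odinger operator with white noise potential is almost surely quantum uniquely ergodic: all its eigenfunctions equidistribute in phase space, at a polynomial rate. Equidistribution also holds for all quasimodes of energy $E$ and width $o(E^{1/2})$, and the exponent $1/2$ is optimal.

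\smallskip

A rough-path lift of the Fourier-truncated noise first reduces the problem, at each energy scale, to a Gaussian matrix. This matrix is then compared with its free counterpart, for which equidistribution follows from a factorization on the Fock space.
\end{abstract}

\maketitle

\section{Introduction and main result}

\subsection{Introduction}

A Schr\"odinger operator on a compact manifold is \emph{quantum uniquely ergodic} (QUE) if every sequence of eigenfunctions with growing eigenvalues equidistributes in position and in direction. When the geodesic flow is ergodic, the theorem of Shnirelman, Zelditch and Colin de Verdi\`ere \cite{shn,zel87,cdv} gives equidistribution along a subsequence of density one. Excluding exceptional subsequences is much harder, and they can exist \cite{hassell}. Rudnick and Sarnak \cite{rs} conjectured QUE in negative curvature, and Lindenstrauss \cite{lind} proved it for Hecke eigenfunctions on compact arithmetic surfaces.

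\smallskip

It is a natural expectation that disorder should produce QUE, whatever the classical dynamics. The rigorous results in this direction concern random bases of degenerate eigenspaces \cite{zel92}, non-local random perturbations of the Laplacian \cite{cg}, and random matrices with independent entries \cite{by,ces}. For a torus with a point scatterer, equidistribution holds along a subsequence of density one \cite{ku,yesha}, but there are scarred eigenfunctions \cite{kr}. The problem we address is that of a random \emph{potential}. The perturbation is then a multiplication operator, and its matrix entries are strongly dependent. In dimension two or more, we know of no earlier example of a potential for which QUE has been proved.

\smallskip

We settle this problem for the canonical model of continuous disorder in dimension three. Let $\T=\R^3/\Lat$ be a flat torus, $\Lat^\ast$ the dual lattice and $e_k(x)=|\T|^{-1/2}e^{ik\cdot x}$ for $k\in\Lat^\ast$. Let $\xi$ be a real white noise on $\T$. Fix a smooth radial function $m:\R^3\to[0,1]$ such that $m(p)=1$ for $|p|\leq\frac12$ and $m(p)=0$ for $|p|\geq 1$. For dyadic $L\geq 1$, set
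\begin{equation}\label{approx}
\xi_L=\sum_{p\in\Lat^\ast}m(p/L)\,\langle e_p,\xi\rangle\, e_p \ ,\qquad H_L=-\Delta+\xi_L+c_L \ ,
\end{equation}
where $c_L$ is the diverging constant defined in (\ref{def-cl}) below. Almost surely, $H_L$ converges in the norm resolvent sense to a self-adjoint operator $H$ with compact resolvent, the \emph{Anderson Hamiltonian}. After the two-dimensional work \cite{ac}, this operator was constructed by Labb\'e \cite{labbe} and by Gubinelli, Ugurcan and Zachhuber \cite{guz}; see also \cite{mvz}. We will recover its existence along the way. Since $\Lat$ is arbitrary, a change of scale covers every non-zero coupling constant.

\smallskip

At high energy, the available results on this model include a delocalized phase in dimension one \cite{dl}, bounds on spectral projectors on surfaces \cite{mz}, and Strichartz estimates on three-dimensional tori \cite{djz}. They do not give equidistribution. For regular potentials or on the lattice, weak coupling leads to the Boltzmann equation and to diffusion \cite{ey,esy}. The work closest to ours is that of Black, Drogin and Hern\'andez \cite{bdh1,bdh2}, who use matrix concentration and self-consistent equations to go beyond the kinetic time on $\mathbb Z^d$. These results describe the evolution of a given initial state, or delocalization lengths. For QUE, we need a form of relaxation which is uniform over \emph{all} states, including those that depend on the disorder.

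\smallskip

Our proof has three steps. We write $E\approx N^2$ for the energy. Fermi's golden rule predicts a scattering rate of order $N$, so the operator must be controlled with an error much smaller than $N$.

\smallskip

$(1)$ We start from the scheme that Deya \cite{deya} implemented for the fractional heat equation, within Hairer's theory \cite{hairer}. The noise is truncated in Fourier space and lifted to a renormalized rough path, on which the solution depends in a locally Lipschitz way. We apply this scheme to the resolvent, at every scale $N$, and with a \emph{complex} coupling constant. Cauchy's inequalities turn the Lipschitz bound into a much finer comparison, which allows us to replace $H$ with a Gaussian matrix $h$.

\smallskip

$(2)$ We study the free version $\hf$ of this matrix, in which Gaussian variables are replaced by free semicircular ones. An approximate factorization of $\hf-E$ splits every quasimode into two waves, each nearly invariant under one collision. Since collisions mix directions and positions, quasimodes equidistribute.

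\smallskip

$(3)$ We express equidistribution of all quasimodes as the invertibility of a weighted block matrix. The intrinsic freeness theorem of Bandeira, Boedihardjo and van Handel \cite{bbvh} transfers this property from $\hf$ to $h$.

\smallskip

Several ingredients are borrowed. The exponential change of unknown in Step $(1)$ goes back to \cite{hl}, and was used in dimension three in \cite{guz,jp,mvz}. Factorizations by creation operators are classical in free probability \cite{lehner}, and linearization by block matrices is due to Haagerup and Thorbj{\o}rnsen \cite{ht}. Weighting a random potential by the square root of the free resolvent is also a known device, see \cite{bdh2} and its references.

\smallskip

For a function $a$ on $\T\times\Sph^2$, let $\bar a$ be its mean for the Liouville measure, that is, for the uniform probability. Define $\Op(a)$ by
$$\Op(a)e_k=a(\cdot\,,k/|k|)\,e_k \quad (k\neq 0) \ ,$$
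and for $k=0$ by the same formula with $a$ averaged over $\Sph^2$. If $a$ only depends on $x$, then $\Op(a)$ is the multiplication by $a$. From now on, $\|\cdot\|$ is the $L^2$ norm or the operator norm.

\begin{theorem}\label{main-theo}
There is $\delta>0$ such that, for every flat torus $\T$ of dimension three, the following statements hold almost surely.

\smallskip

\noindent
$(i)$ There is $C<\infty$ such that for all $E\geq 1$, all $u\in\Dom(H)$ with $\|u\|=1$ and all $a\in C^8(\T\times\Sph^2)$,
\begin{equation}\label{main-bound}
\big|\langle u,\Op(a)u\rangle-\bar a\big|\leq C\,\|a\|_{C^8}\bigg\{E^{-\delta}+\Big(\frac{\|(H-E)u\|}{\sqrt E}\Big)^{1/2}\bigg\} \ .
\end{equation}

\noindent
$(ii)$ For every $\ep>0$, there are $u_k\in\Dom(H)$, $k\in\Lat^\ast$, such that as $|k|\to\infty$,
$$\|u_k-e_k\|\to 0\qquad\text{and}\qquad \|(H-|k|^2)u_k\|=O(|k|^{1+\ep}) \ .$$
\end{theorem}

The functions in $(ii)$ concentrate on a single direction, so the power of $E$ in the denominator of (\ref{main-bound}) cannot be increased. The roughness of the noise is essential: for a bounded potential, $e_k$ itself is a quasimode of bounded width.

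\begin{corollary}\label{main-cor}
Almost surely, the following statements hold.

\smallskip

\noindent
$(i)$ The operator $H$ is QUE. Every normalized eigenfunction $u$ with eigenvalue $E\geq 1$ satisfies $|\langle u,\Op(a)u\rangle-\bar a|\leq CE^{-\delta}\|a\|_{C^8}$. Moreover, for every embedded ball $B$ of radius at least $E^{-\delta/20}$,
$$\int_B|u|^2=\frac{|B|}{|\T|}\big(1+O(E^{-\delta/20})\big) \ .$$

\noindent
$(ii)$ Let $\varphi\in C_c^\infty(\R;\R)$ satisfy $\int\varphi^2=1$. For all $E\geq 2$, $\tau>0$ and every normalized $u_0\in\Ran \mathbf 1_{[E,\infty)}(H)$, the solution $u_t=e^{-itH}u_0$ satisfies
$$\Big|\frac1\tau\int_\R\varphi(t/\tau)^2\,\langle u_t,\Op(a)u_t\rangle\,dt-\bar a\Big|\leq C_\varphi\|a\|_{C^8}\big\{E^{-\delta}+(\tau\sqrt E)^{-1/2}\big\} \ .$$
\end{corollary}

Section \ref{sec:lifted} is deterministic and deals with the resolvent associated with a lift. In Section \ref{sec:construction} we construct the lift of the white noise and complete Step $(1)$. Steps $(2)$ and $(3)$ occupy Sections \ref{sec:free} and \ref{sec:gauss}, and the main results are proved in Sections \ref{subsec:proof-i}--\ref{subsec:proof-ii}. Some estimates on lattice sums are gathered in the appendix.

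\subsection{Further work}
The following questions are not answered here.

\smallskip

\noindent
\textbf{(1)} Our exponent $\delta$ is small and far from the rate suggested by random matrix theory. A sharp rate would require control of much narrower spectral windows.

\smallskip

\noindent
\textbf{(2)} We expect a similar result on other closed three-manifolds, and for a range of fractional noises. For the white noise in dimension two, the predicted scattering rate stays bounded and our argument does not apply.

\smallskip

\noindent
\textbf{(3)} The mechanism is scattering by a rough potential. It gives no information on smooth metrics, and in particular none on the conjecture of \cite{rs}.

\subsection{Besov spaces and notation}
The parameters $N,L$ and $\Lambda=L/N$ are dyadic and at least $1$. Set $\T_N=\R^3/N\Lat$ and $\lb{k}=(1+|k|^2)^{1/2}$. On a torus, $\nsum$ denotes the sum over the dual lattice divided by the volume of the torus. By comparison with an integral, and uniformly over the tori $\T_N$,
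\begin{equation}\label{conv}
\nsum_l\lb{l}^{-s}\lb{k-l}^{-t}\lesssim\lb{k}^{3-s-t}\qquad\text{if } 0<s,t<3 \text{ and } s+t>3 \ .
\end{equation}
A Fourier multiplier and its symbol are denoted by the same letter, and $K=(1-\Delta)^{-1}$.

\smallskip

Let $(\varrho_j)_{j\geq -1}$ be a radial dyadic partition of unity, $\Delta_j$ the associated blocks, and $\|f\|_\gamma=\sup_j2^{j\gamma}\|\Delta_jf\|_{L^\infty}$ the norm of $\cac^\gamma$. We use Bony's decomposition $fg=f\prec g+f\circ g+g\prec f$ as in \cite{gip}. Functions on $\T_N$ are seen as periodic functions on $\R^3$, so that the constants in the corresponding estimates do not depend on $N$.

\smallskip

Implicit constants may depend on $\Lat$, $m$ and the fixed small exponents. In almost sure statements they may also depend on the realization. They never depend on $N$, $L$, the energy or the observable.

\section{Lifted operator}\label{sec:lifted}

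In this section we work on $\T_N$, with the fixed exponents
$$\boxed{\alpha=\tfrac{9}{20} \ ,\qquad \beta=\tfrac{11}{20}} \ .$$

\subsection{Setting}

\begin{definition}\label{def:lift}
Given a smooth real function $\zeta$ on $\T_N$ and real numbers $\fa,\fb,\fd$, set
$$X=K\zeta \ ,\quad Y=K(|\nabla X|^2-\fa) \ ,\quad S=\nabla X\cdot\nabla Y \ ,\quad U=|\nabla Y|^2-\fb \ .$$
The associated \emph{lift} is
$$\bz=(X,Y,S,U,X\circ S,\fd)\in\cac^{\alpha}\times\cac^{9/10}\times\cac^{-\beta}\times\cac^{-1/10}\times\cac^{-1/10}\times\R \ ,$$
and $|\bz|$ is its norm in this product. For $g\in\C$, we put
$$\ch(g)=-\Delta+g\zeta+g^2(\fa+\fd)+g^4\fb \ .$$
\end{definition}

The component $X\circ S$ plays the part of the L\'evy area of \cite{deya}: it controls a product which is just outside the Young regime.

\begin{lemma}\label{lem:product}
For smooth complex functions $W,Z$, the product $e^{2W}Z\in\cac^{-\beta}$ is a Lipschitz function of the triple $(W,Z,W\circ Z)$ on the unit ball of $\cac^\alpha\times\cac^{-\beta}\times\cac^{\alpha-\beta}$.
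\end{lemma}

\begin{proof}
We use the following facts from \cite[Section 2]{gip}, whose proofs apply unchanged to complex functions. The two paraproducts are bounded from $\cac^\alpha\times\cac^{-\beta}$ to $\cac^{-\beta}$. The resonant product is bounded from $\cac^{s}\times\cac^t$ to $\cac^{s+t}$ when $s+t>0$. The map $W\mapsto W^\sharp=e^{2W}-2e^{2W}\prec W$ is Lipschitz from bounded subsets of $\cac^\alpha$ to $\cac^{2\alpha}$. Finally, since $\alpha<\beta<2\alpha$, the commutator $\mathrm{Com}(f,W,Z)=(f\prec W)\circ Z-f(W\circ Z)$ is bounded from $\cac^\alpha\times\cac^\alpha\times\cac^{-\beta}$ to $\cac^{2\alpha-\beta}$. It then suffices to write
$$e^{2W}\circ Z=2e^{2W}(W\circ Z)+\mathrm{Com}(2e^{2W},W,Z)+W^\sharp\circ Z \ .\qedhere$$
\end{proof}

\subsection{Continuity and analyticity of the resolvent}

\begin{proposition}\label{prop:resolvent}
There is $r_0>0$, independent of $N$, with the following property. Let $A\geq 1$, and let $\bz,\bz'$ be two lifts with norms at most $A$. Then $\crr(g)=(\ch(g)+1)^{-1}$ and its analogue $\crr'(g)$ exist and are holomorphic for $|g|<2r_0/A$. They are positive for real $g$. For $|g|\leq r_0/A$,
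\begin{equation}\label{res-0}
\|\crr(g)-K\|\lesssim A|g| \ ,
\end{equation}
and $\crr(g)-\crr'(g)=B_1+B_2$, where $B_1=-gK(\zeta-\zeta')K$ and
\begin{equation}\label{res-1}
\|B_1\|\lesssim A|g|\,|\bz-\bz'| \ ,\qquad \|B_2\|\lesssim (A|g|)^2\,|\bz-\bz'| \ .
\end{equation}
Along a Cauchy sequence of lifts with norms at most $A$, the operators $\crr(g)$ converge in norm to an injective operator.
\end{proposition}

\begin{proof}
Set $W=-gX+g^2Y$. Using $\Delta X=X-\zeta$ and $\Delta Y=Y-|\nabla X|^2+\fa$, we find
$$\cl(g):=e^W(\ch(g)+1)e^W=-\dive(e^{2W}\nabla\,\cdot\,)+e^{2W}+e^{2W}Z \ ,$$
with
$$Z=g\zeta+g^2(\fa+\fd)+g^4\fb-\Delta W-|\nabla W|^2=gX+g^2(\fd-Y)+2g^3S-g^4U \ .$$
In the expansion of $W\circ Z$, the term $X\circ S$ is part of the lift. In all the other terms, the sum of the regularities is positive. Hence for $A|g|\leq 1$ the triple $(W,Z,W\circ Z)$ has norm $O(A|g|)$, and the two triples associated with $\bz,\bz'$ are at distance $O(|\bz-\bz'|)$. For small $A|g|$, Lemma \ref{lem:product} gives the same bounds for $e^{2W}Z$ in $\cac^{-\beta}$.

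Any $f\in\cac^{-\beta}$ can be written $f=Kf-\dive(\nabla Kf)$, with $Kf$ and $\nabla Kf$ bounded since $\beta<1$. So multiplication by $f$ maps the Sobolev space $H^1(\T_N)$ to $H^{-1}(\T_N)$, with norm $O(\|f\|_{-\beta})$. As operators from $H^1$ to $H^{-1}$, we thus have
$$\cl(g)=1-\Delta+O(A|g|) \ ,\qquad \cl(g)-\cl'(g)=O(|\bz-\bz'|) \ .$$
For $r_0$ small and $|g|<2r_0/A$, the operator $\cl(g)$ is invertible by a Neumann series, and it is positive if $g$ is real. On this disc, $\crr(g)=e^W\cl(g)^{-1}e^W$ is holomorphic and satisfies
$$\|\crr(g)\|\lesssim 1 \ ,\qquad \|\crr(g)-\crr'(g)\|\lesssim|\bz-\bz'| \ .$$
The Taylor series of $\crr$ at the origin starts with $K-gK\zeta K$, so (\ref{res-0}) and (\ref{res-1}) follow from Cauchy's inequalities. Along a Cauchy sequence, $W$ converges uniformly and $\cl(g)$ converges to an invertible operator. This proves the last assertion.
\end{proof}

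\section{Construction of the lift and truncation}\label{sec:construction}

\subsection{Main statements}
The field $\zeta(y)=N^{-3/2}\xi(y/N)$ is a white noise on $\T_N$. Let $\zeta_\Lambda=m(\cdot/\Lambda)\zeta$ be its Fourier truncation. In Definition \ref{def:lift}, applied to $\zeta_\Lambda$, we choose
$$\fa=\fa(N,\Lambda)=\esp|\nabla X|^2 \ ,\qquad \fb=\fb(N,\Lambda)=\esp|\nabla Y|^2 \ .$$
We then define
\begin{equation}\label{def-cl}
c_L=\fa(1,L)+\fb(1,L) \ ,\qquad \fd=N^{-1}c_{N\Lambda}-\fa(N,\Lambda)-N^{-1}\fb(N,\Lambda) \ ,
\end{equation}
and denote the resulting lift by $\bz^{N,\Lambda}$. With these choices, the unitary change of scale from $\T$ to $\T_N$ transforms
\begin{equation}\label{scaling}
N^{-2}H_{N\Lambda}\qquad\text{into}\qquad \ch(N^{-1/2}) \ .
\end{equation}

\begin{proposition}\label{prop:lift}
There is an absolute constant $\theta\in(0,\frac14]$ such that almost surely, for every $\ep>0$ and all $N\geq 1$, $\Lambda'\geq\Lambda\geq 1$,
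$$|\bz^{N,\Lambda}|\lesssim N^\ep \ ,\qquad |\bz^{N,\Lambda'}-\bz^{N,\Lambda}|\lesssim N^\ep\Lambda^{-\theta} \ .$$
\end{proposition}

The proof is given in Sections \ref{subsec:chaos} and \ref{subsec:constant}. We first draw the consequences. Fix $\chi\in C_c^\infty((\frac14,8);[0,1])$ equal to $1$ on $[\frac12,5]$, and let $J$ be the projection on the frequencies $|k|\leq L/4$.

\begin{proposition}\label{prop:trunc}
Almost surely, $H_L$ converges in the norm resolvent sense to a self-adjoint operator $H$ with compact resolvent. Set $\chi_H=\chi(H/N^2)$ and $\chi_L=\chi(H_L/N^2)$. For every $\ep>0$, all large $N$ and all $\Lambda\geq 16$,
\begin{equation}\label{trunc}
\|\chi_H-\chi_L\|\lesssim N^{-1/2+\ep} \ ,\qquad \|\chi_L(H-H_L)\chi_H\|\lesssim N^{1+\ep}\Lambda^{-\theta} \ ,
\end{equation}
where the second operator means $\chi_L(H\chi_H)-(H_L\chi_L)\chi_H$.
\end{proposition}

\begin{proof}
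Set $R_L=N^2(H_L+N^2)^{-1}$ and $R_0=N^2(N^2-\Delta)^{-1}$. We apply Proposition \ref{prop:resolvent} through (\ref{scaling}), with $g=N^{-1/2}$ and $A=O(N^\ep)$. For large $N$, the positive compact operators $R_L$ converge in norm, as $L\to\infty$, to an injective operator $R$. This proves the first assertion, with $R=N^2(H+N^2)^{-1}$. Renaming $\ep$, we also obtain
$$\|R-R_0\|+\|R_L-R_0\|\lesssim N^{-1/2+\ep} \ ,\qquad R-R_L=B_1+B_2 \ ,$$
where
$$\|B_1\|\lesssim N^{-1/2+\ep}\Lambda^{-\theta} \ ,\qquad \|B_2\|\lesssim N^{-1+\ep}\Lambda^{-\theta} \ ,\qquad JB_1J=0 \ .$$
The last identity holds because $\xi_{L'}-\xi_L$ has no frequency in $\{|p|\leq L/2\}$ when $L'\geq L$.

Let $\psi\in C_c^\infty((\frac14,8))$. Then $\psi(H/N^2)=f(R)$ for a fixed $f\in C_c^\infty(\R)$, and likewise for $H_L$ and $-\Delta$. By Fourier inversion and the bound $\|e^{itR}-e^{itR_0}\|\leq|t|\,\|R-R_0\|$, both $\psi(H/N^2)$ and $\psi(H_L/N^2)$ are within $O(N^{-1/2+\ep})$ of $\psi(-\Delta/N^2)$. This gives the first estimate in (\ref{trunc}). Since $(1-J)\psi(-\Delta/N^2)=0$, it also gives
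\begin{equation}\label{tails}
\|(1-J)\psi(H/N^2)\|+\|(1-J)\psi(H_L/N^2)\|\lesssim N^{-1/2+\ep} \ .
\end{equation}
For $\psi(s)=(1+s)\chi(s)$, we have
$$\chi_L(H-H_L)\chi_H=-N^2\,\psi(H_L/N^2)\,(B_1+B_2)\,\psi(H/N^2) \ .$$
Writing $B_1=(1-J)B_1+JB_1(1-J)$ and using (\ref{tails}), we get the second estimate.
\end{proof}

We now introduce the matrix model. Fix $\kappa\in(0,\frac1{20}]$, and for the rest of the paper (Sections \ref{subsec:chaos} and \ref{subsec:constant} excepted) choose $\Lambda$ such that
\begin{equation}\label{param}
\boxed{N^\kappa\leq\Lambda<2N^\kappa \ ,\qquad L=N\Lambda \ ,\qquad E\in[N^2,4N^2]} \ ,
\end{equation}
with $N$ large. Let $P$ be the projection on the frequencies $|k|\leq L^2$. Split $\xi_L=\xi^{\mathrm{low}}+V$, where $\xi^{\mathrm{low}}$ contains the frequencies $|p|\leq\sqrt N$. The Fourier coefficients of $V$ have variances
$$\mu(p)=m(p/L)^2\,\mathbf 1_{\{|p|>\sqrt N\}} \ .$$
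Our Gaussian matrix is
$$h=-\Delta+c_L+PVP\qquad\text{acting on }\Ran P \ .$$
We will use that $|c_L|\lesssim L$, see (\ref{cl-asymp}).

\begin{corollary}\label{cor:exchange}
Almost surely, the following holds for all large $N$ and all $\eta\in[N\Lambda^{-\theta/2},N^{5/4}]$. If $\|u\|=1$ and $\|(H-E)u\|\leq\eta$, then there is $u'\in\Ran P$ such that
$$\|u-u'\|\lesssim N^{-1/3} \ ,\qquad \|(h-E)u'\|\lesssim\eta \ .$$
The same is true with the roles of $(H,\Dom H)$ and $(h,\Ran P)$ exchanged.
\end{corollary}

\begin{proof}
Set $u_1=\chi_L\chi_Hu$. We have $\|u-\chi_Hu\|\lesssim\eta N^{-2}$, so (\ref{trunc}) with small $\ep$ gives $\|u-u_1\|\lesssim N^{-1/3}$ and
$$\|(H_L-E)u_1\|\leq\|(H-E)u\|+\|\chi_L(H-H_L)\chi_H\|\lesssim\eta \ .$$
The usual bound on Gaussian trigonometric polynomials gives, almost surely,
$$\|\xi_L\|_{L^\infty}\lesssim L^{3/2+\ep}\lesssim N^2 \ ,\qquad \|\xi^{\mathrm{low}}\|_{L^\infty}\lesssim N^{3/4+\ep}\lesssim\eta \ .$$
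Hence $\|\Delta u_1\|\lesssim N^2$ and $\|(1-P)u_1\|\lesssim N^2L^{-4}$. The vector $u'=Pu_1$ is suitable, because
$$(h-E)u'=P(H_L-E)u_1-P\xi_L(1-P)u_1-P\xi^{\mathrm{low}}u' \ .$$
Conversely, let $u'\in\Ran P$ be normalized with $\|(h-E)u'\|\leq\eta$. Then $\|\Delta u'\|\lesssim N^2$. The function $(1-P)\xi_Lu'$ only involves frequencies of $u'$ above $L^2/2$, so its norm is $O(N^4L^{-4})$. Therefore $\|(H_L-E)u'\|\lesssim\eta$, and we take $u=\chi_H\chi_Lu'$, using the adjoint of (\ref{trunc}).
\end{proof}

\subsection{Chaos estimates}\label{subsec:chaos}
The \emph{spectral density} of a centered stationary field on $\T_N$ is the function $f$ such that its covariance is $\nsum_kf(k)e^{ik\cdot(y-y')}$. For a field in the $n$-th Wiener chaos with Fourier kernel $\phi$, one has $f(k)\leq n!\nsum_{k_1+\dots+k_n=k}|\phi(k_1,\dots,k_n)|^2$. We call the variables $k_j$ the \emph{legs} of the kernel.

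\begin{lemma}\label{lem:chaos}
For every $\ep>0$ there is $\vartheta>0$ such that, uniformly in $N$ and $\Lambda$, the spectral densities of
$$X \ ,\quad Y \ ,\quad S \ ,\quad U \ ,\quad X\circ S-\esp[X\circ S]$$
are $O(\lb{k}^{-s+\ep})$ with $s=4,5,2,3,3$ respectively, and $\esp[X\circ S]=O(1)$. For the increments between $\Lambda$ and $2\Lambda$, the same bounds hold with an additional factor $\Lambda^{-2\vartheta}$ for the densities and $\Lambda^{-\vartheta}$ for the mean.
\end{lemma}

\begin{proof}
Write $\lessapprox$ for a bound which holds up to an arbitrarily small power of $\lb{k}$, and set $\nu(p)=p\lb{p}^{-2}$. Each free leg $l$ carries a factor $m(l/\Lambda)$, and each contracted leg a factor $m(l/\Lambda)^2$. We omit these factors, and only use that they are even and bounded by $1$. We ignore signs and combinatorial constants.

\smallskip

\emph{The fields $X$ and $Y$.} The kernel of $X$ is $\lb{k}^{-2}$, and that of $|\nabla X|^2-\fa$ is $\nu(k_1)\cdot\nu(k_2)$. By (\ref{conv}), the density of $Y$ is $O(\lb{k}^{-5})$ and that of $\nabla Y$ is $O(\lb{k}^{-3})$.

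\smallskip

\emph{The field $S$.} Its third chaos has kernel $\big(\nu(k_0)\cdot\nu(k_1+k_2)\big)\big(\nu(k_1)\cdot\nu(k_2)\big)$, so its density is $\lessapprox\lb{k}^{-2}$. Its first chaos has kernel
$$\nsum_l\big(\nu(l)\cdot\nu(l+k)\big)\big(\nu(l)\cdot\nu(k)\big) \ .$$
By oddness we may replace $\nu(l+k)$ with $\nu(l+k)-\nu(l)$. This difference is $O(\lb{k}\lb{l}^{-2})$ for $|l|\geq2\lb{k}$, and always $O(\lb{l+k}^{-1}+\lb{l}^{-1})$. So the kernel is $\lessapprox\lb{k}^{-1}$, and the density is again $\lessapprox\lb{k}^{-2}$.

\smallskip

\emph{The field $U$.} The density of its fourth chaos is bounded by the convolution of $\lb{\cdot}^{-3}$ with itself, which is $\lessapprox\lb{k}^{-3}$. By Cauchy--Schwarz and (\ref{conv}), the kernel of its second chaos is at most
$$\lb{k_1}^{-1}\lb{k_2}^{-1}\nsum_l\lb{l}^{-2}\lb{k_1+l}^{-1}\lb{k_2-l}^{-1}\lesssim\lb{k_1}^{-3/2}\lb{k_2}^{-3/2} \ ,$$
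which leads to the same convolution.

\smallskip

\emph{The field $X\circ S$.} The symbol of the resonant product is $\varrho(p,q)=\sum_{|i-j|\leq1}\varrho_i(p)\varrho_j(q)$. It is supported where $\lb{p}\approx\lb{q}$, and satisfies $\varrho(-l,l)=1$ and $|\varrho(-l,l+k)-1|\lesssim\min(1,|k|/\lb{l})$. Let $k$ be the total frequency. The terms in which the leg of $X$ is not contracted have density at most
$$\nsum_{p\,:\,\lb{p}\approx\lb{k-p}}\lb{p}^{-4}\lb{k-p}^{-2+\ep}\lesssim\lb{k}^{-3+\ep} \ .$$
If this leg is contracted with $k_0$, we get the kernel of $\nabla Y$ multiplied by
$$\nsum_l\varrho(-l,l+k)\lb{l}^{-2}\nu(l)=\nsum_l\big(\varrho(-l,l+k)-1\big)\lb{l}^{-2}\nu(l)\lessapprox1 \ .$$
If it is contracted with $k_1$ (or, symmetrically, with $k_2$), then $k=k_0+k_2$ and the kernel is at most
$$\lb{k_0}^{-1}\lb{k_2}^{-1}\nsum_{l\,:\,\lb{l}\gtrsim\lb{k}}\lb{l}^{-3}\lb{l+k_2}^{-1}\lesssim\lb{k_0}^{-1}\lb{k_2}^{-1}\lb{k}^{-1} \ .$$
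In both cases the density is $\lessapprox\lb{k}^{-3}$. For the mean, stationarity and $\varrho(-l,l)=1$ give
$$\esp[X\circ S]=\esp[XS]=-\tfrac12\esp[X^2\Delta Y]=\tfrac12\esp\big[X^2(|\nabla X|^2-\fa)\big]-\tfrac12\esp[X^2Y] \ .$$
The first term equals $|\esp[X\nabla X]|^2=0$. The second is a sum dominated by $\nsum_{k,l}\lb{k}^{-3}\lb{l}^{-3}\lb{k+l}^{-2}$, which is $O(1)$.

\smallskip

\emph{Increments.} Passing from $\Lambda$ to $2\Lambda$ produces finitely many terms in which the cut-off of one leg $l$ is replaced by a difference of cut-offs. This difference is even, so the cancellations by oddness persist. It is also $O(\Lambda^{-\vartheta}\lb{l}^{\vartheta})$. For small $\vartheta$, every sum above still converges with this additional power, and the final exponents change by $O(\vartheta)$.
\end{proof}

Apply the lemma with $\ep=\frac1{100}$. Let $F$ be one of the five fields, and $\cac^\gamma$ its space in Definition \ref{def:lift}. By hypercontractivity, $\esp|\Delta_jF(y)|^p\lesssim_p2^{-jp(\gamma+1/50)}$. Bernstein's inequality $\|\Delta_jF\|_{L^\infty}\lesssim2^{3j/p}\|\Delta_jF\|_{L^p(\T_N)}$ then gives, for all large $p$,
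$$\esp\|F\|_\gamma^p\lesssim_pN^3 \ ,\qquad \esp\|F^{2\Lambda}-F^{\Lambda}\|_\gamma^p\lesssim_pN^3\Lambda^{-\vartheta p} \ .$$
Use the Borel--Cantelli lemma over the dyadic pairs $(N,\Lambda)$, and sum the increments. This proves Proposition \ref{prop:lift} for these components, with $\theta=\min(\frac\vartheta2,\frac14)$.

\subsection{Estimation of the renormalization constants}\label{subsec:constant}
It remains to treat the component $\fd$. Set $\nu_N(p)=p/(N^2+|p|^2)$. With sums over $\Lat^\ast$ and $L=N\Lambda$,
\begin{equation}\label{ab}
\begin{aligned}
N\fa(N,\Lambda)&=\nsum_km(k/L)^2|\nu_N(k)|^2 \ ,\\
\fb(N,\Lambda)&=2\nsum_{k,l}m(k/L)^2m(l/L)^2|\nu_N(k+l)|^2\big(\nu_N(k)\cdot\nu_N(l)\big)^2 \ .
\end{aligned}
\end{equation}
By (\ref{def-cl}),
$$N\fd=\big[\fa(1,L)-N\fa(N,\Lambda)\big]+\big[\fb(1,L)-\fb(N,\Lambda)\big] \ .$$
We use $|\nu_1(p)-\nu_N(p)|\leq\lb{p}^{-1}\min(1,N^2\lb{p}^{-2})$. The first bracket is then $O(N)$, and it changes by $O(N^2/L)$ when $L$ is doubled. The summand of the second bracket is at most a constant times
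$$\lb{k}^{-2}\lb{l}^{-2}\lb{k+l}^{-2}\sum_{p\in\{k,l,k+l\}}N^{1/2}\lb{p}^{-1/2} \ .$$
By (\ref{conv}) this is summable, even after multiplication by $\lb{k}^{1/4}+\lb{l}^{1/4}$. So the second bracket is $O(N^{1/2})$, with increments $O(N^{1/2}L^{-1/4})$. Hence $\fd=O(1)$, with increments $O(\Lambda^{-1/4})$, and Proposition \ref{prop:lift} is proved.

\section{Equidistribution in the free model}\label{sec:free}

From now on we work on $\T$, under (\ref{param}). This section is deterministic.

\subsection{Setting}
Write $PVP=\sum_{i\in I}\gamma_iA_i$, with finitely many independent standard real Gaussian variables $\gamma_i$ and self-adjoint matrices $A_i$. For an operator $A$ on $\Ran P$, set
\begin{equation}\label{def-phi}
\Phi[A]=\sum_{i\in I}A_iAA_i=\esp[PVAVP]=\nsum_p\mu(p)\,Pe^{ip\cdot x}Ae^{-ip\cdot x}P \ .
\end{equation}
Let $\mathcal F=\bigoplus_{n\geq0}(\C^I)^{\otimes n}$ be the full Fock space, and $\mathsf l_i$ its left creation operators. They satisfy $\mathsf l_i^\ast\mathsf l_j=\delta_{ij}$, and the $\mathsf l_i+\mathsf l_i^\ast$ form a free semicircular family. On $\Ran P\otimes\mathcal F$, define
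$$\ell=\sum_{i\in I}A_i\otimes\mathsf l_i \ ,\qquad \hf=-\Delta+c_L+\ell+\ell^\ast \ .$$
We identify $A$ with $A\otimes1$. The basic rule is
\begin{equation}\label{rule}
\ell^\ast A\,\ell=\Phi[A] \ .
\end{equation}

Our observables are the operators
$$B_{q,b}=P\Op\big(e^{iq\cdot x}b(\omega)\big)P \ ,\qquad q\in\Lat^\ast \ ,\quad b\in C^4(\Sph^2) \ .$$
We write $b(l)=b(l/|l|)$ for $l\neq0$, and $b(0)$ for the mean of $b$. The pair $(q,b)$ is called \emph{admissible} if $|q|\leq N$, $\|b\|_{C^4}\leq1$, and either $q\neq0$ or $b$ has mean zero. In that case $\|B_{q,b}\|\leq1$.

\subsection{Quasimodes of the free operator}

\begin{proposition}\label{prop:free}
There is $C_0\geq1$ such that for all large $N$, all $\eta\in[N/\Lambda,N]$, all admissible $(q,b)$ and all $u\in\Ran P\otimes\mathcal F$,
\begin{equation}\label{free-ineq}
|\langle u,B_{q,b}u\rangle|\leq C_0\Big(\frac\eta N\Big)^{1/2}\Big\{\|u\|^2+\eta^{-2}\|(\hf-E)u\|^2\Big\} \ .
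\end{equation}
\end{proposition}

\begin{proof}
Let $\|u\|=1$. It suffices to prove that
\begin{equation}\label{free-goal}
\|(\hf-E)u\|\leq\eta\quad\Longrightarrow\quad|\langle u,B_{q,b}u\rangle|\lesssim\rho:=(\eta/N)^{1/2} \ .
\end{equation}
Indeed, (\ref{free-goal}) is trivial for $\eta>N$, and (\ref{free-ineq}) follows by applying it to $\max(\eta,\|(\hf-E)u\|)$ in place of $\eta$. So assume the hypothesis of (\ref{free-goal}), and note that $\rho\geq N^{-1/3}$. Set
\begin{equation}\label{def-m}
\Gamma=\frac{\sqrt E}{4\pi}+\eta\approx N \ ,\qquad M_\pm(l)=\frac1{|l|^2-E\mp i\Gamma} \ ,\qquad |M|=|M_\pm| \ .
\end{equation}
The sums involving $M_\pm$ that we need are estimated in Lemma \ref{lem:sums}.

\smallskip

\emph{Step 1: factorization.} By (\ref{def-phi}), $\Phi[M_\pm]$ is a Fourier multiplier. We claim that
\begin{equation}\label{self-energy}
\Big|\Phi[M_\pm](k)-c_L\mp i\frac{\sqrt E}{4\pi}\Big|\lesssim\frac{N^2+|k|^2}{L} \ .
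\end{equation}
For $|k|\leq L^2-L$, the symbol $\Phi[M_\pm](k)$ differs from the sum in Lemma \ref{lem:sums}$(b)$ only by the terms $|k-l|\leq\sqrt N$, which contribute $O(N^{1/2})$. For larger $k$ the left-hand side is $O(L)$. This proves the claim.

By (\ref{rule}), $\|\ell\|^2=\|\Phi[1]\|\lesssim L^3\lesssim N^4$, so $\|\Delta u\|\lesssim N^2$. The error term in (\ref{self-energy}), applied to $u$, therefore has norm $O(N^2/L)=O(\eta)$. Now define
$$v_\pm=(M_\pm^{-1}+\ell)u \ ,\qquad T_\pm=-\ell^\ast M_\pm \ .$$
Then
\begin{equation}\label{split}
v_--v_+=2i\Gamma u \ ,
\end{equation}
and by (\ref{rule}) and (\ref{self-energy}),
$$(1-T_\pm)v_\pm=\big(M_\pm^{-1}+\ell+\ell^\ast+\Phi[M_\pm]\big)u=(\hf-E\mp i\eta)u+O(\eta)=O(\eta) \ .$$

\emph{Step 2: almost invariance.} By (\ref{rule}) and Lemma \ref{lem:sums}$(a)$,
$$\|T_\pm\|^2=\big\|\Phi[|M|^2]\big\|\leq\nsum_l|M(l)|^2\leq1-\frac{\eta}{2\Gamma} \ .$$
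Hence $\|(1-T_\pm)^{-1}\|\lesssim N/\eta$, and $\|v_\pm\|\lesssim N$. Since $T_\pm$ is a contraction,
\begin{equation}\label{invariance}
\|v_\pm-T_\pm^\ast v_\pm\|^2\leq2\Re\langle v_\pm,(1-T_\pm)v_\pm\rangle\lesssim N\eta=N^2\rho^2 \ .
\end{equation}
Moreover $\|(1-J)T_\pm^\ast\|^2=\|\Phi[(1-J)|M|^2]\|\lesssim L^{-1}$. Together with (\ref{invariance}), this gives
\begin{equation}\label{v-tail}
\|(1-J)v_\pm\|\lesssim N\rho \ .
\end{equation}

\emph{Step 3: one collision.} Fix $\sigma,\tau\in\{+,-\}$. Let $|q|\leq N$ and $\|b\|_{L^\infty}\leq1$, without assuming admissibility. By (\ref{invariance}) and (\ref{rule}),
$$\langle v_\sigma,B_{q,b}v_\tau\rangle=\langle T_\sigma^\ast v_\sigma,B_{q,b}T_\tau^\ast v_\tau\rangle+O(N^2\rho)=\langle v_\sigma,\Phi[M_\sigma B_{q,b}M_{-\tau}]v_\tau\rangle+O(N^2\rho) \ .$$
By (\ref{def-phi}), the operator $\Phi[M_\sigma B_{q,b}M_{-\tau}]$ sends $e_k$ to $Pe_{k+q}$ multiplied by
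$$\nsum_{l\,:\,|l|,|l+q|\leq L^2}\mu(k-l)M_\sigma(l+q)b(l)M_{-\tau}(l) \ .$$
We compare this number with
$$\lambda(q,b)=\nsum_lM_\sigma(l+q)b(l)M_{-\tau}(l) \ .$$
Both have modulus at most $1$, by Cauchy--Schwarz. If $|k|\leq L/4$, they only differ through the terms with $|l-k|\leq\sqrt N$ or $|l|\geq L/4$. These contribute $O(N^{-1/2})$ and $O(L^{-1})$ respectively. Using (\ref{v-tail}) for the remaining frequencies $k$, we conclude that
\begin{equation}\label{collision}
\langle v_\sigma,B_{q,b}v_\tau\rangle=\lambda(q,b)\,\langle v_\sigma,B_{q,1}v_\tau\rangle+O(N^2\rho) \ .
\end{equation}

\emph{Step 4: conclusion.} Let $(q,b)$ be admissible. If $q\neq0$, then $|\lambda(q,1)|\leq1-c$ by Lemma \ref{lem:sums}$(c)$. Thus (\ref{collision}) with $b=1$ shows that $\langle v_\sigma,B_{q,1}v_\tau\rangle=O(N^2\rho)$. If $q=0$, then $|\lambda(0,b)|\lesssim N^{-1/3}$ by Lemma \ref{lem:sums}$(d)$. In both cases (\ref{collision}) yields $\langle v_\sigma,B_{q,b}v_\tau\rangle=O(N^2\rho)$, for all four choices of signs. By (\ref{split}), this proves (\ref{free-goal}).
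\end{proof}

\section{Back to the Gaussian model}\label{sec:gauss}

\subsection{Intrinsic freeness}
We rely on the following result.

\begin{theorem}[{\cite[Theorem 2.10]{bbvh}}]\label{theo:bbvh}
Let $G_0,G_1,\dots,G_n$ be self-adjoint complex $d\times d$ matrices, and $\gamma_1,\dots,\gamma_n$ independent standard real Gaussian variables. Set
$$\cg=G_0+\sum_{i=1}^n\gamma_iG_i \ ,\qquad \cg_{\mathrm{free}}=G_0\otimes1+\sum_{i=1}^nG_i\otimes(\mathsf l_i+\mathsf l_i^\ast) \ ,$$
$$\sigma(\cg)^2=\Big\|\sum_{i=1}^nG_i^2\Big\| \ ,\qquad v(\cg)^2=\sup_{\Tr(Q^\ast Q)\leq1}\esp\big|\Tr[Q(\cg-G_0)]\big|^2 \ .$$
For every $s\geq0$, with probability at least $1-e^{-s^2}$, every point of $\spec(\cg)$ is within distance
$$C\big\{\sigma(\cg)^{1/2}v(\cg)^{1/2}(\log d)^{3/4}+v(\cg)s\big\}$$
of $\spec(\cg_{\mathrm{free}})$, where $C$ is a universal constant.
\end{theorem}

In \cite{bbvh}, the coefficient of $s$ is a parameter $\sigma_\ast(\cg)\leq v(\cg)$. The theorem cannot be applied directly to $h$, for which $\sigma$ is of order $L^{3/2}$. We therefore introduce, for $w\geq L$, the weight
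$$\Psi(k)=\Big(\frac{w}{w+\big||k|^2-E\big|}\Big)^{1/2} \ .$$

\begin{lemma}\label{lem:param}
For $L\leq w\leq N^{5/4}$, the matrix $\cg=\Psi PVP\Psi$ satisfies
$$\sigma(\cg)^2\lesssim wL \ ,\qquad v(\cg)^2\lesssim w^2N^{-1/2}\log^2N \ ,\qquad \|\Psi(\ell+\ell^\ast)\Psi\|\lesssim(wL)^{1/2} \ .$$
\end{lemma}

\begin{proof}
We have $\sigma(\cg)^2=\|\Psi\Phi[\Psi^2]\Psi\|\leq\sup_k\nsum_{|l-k|\leq L}\Psi(l)^2$. If $|k|\geq4L$, this sum is $O(L^3\cdot wL^{-2})$. Otherwise, we split it according to the dyadic size $w_1\gtrsim w$ of $w+\big||l|^2-E\big|$. Lemma \ref{lem:count} bounds it by
$$\sum_{w\lesssim w_1\lesssim L^2}\frac w{w_1}\,w_1(N+\sqrt{w_1})\lesssim w(N\log N+L)\lesssim wL \ .$$
The third estimate follows, since $\|\Psi\ell\Psi\|^2=\sigma(\cg)^2$ by (\ref{rule}).

The Fourier coefficients of $V$ are orthogonal in $L^2(\mathbb P)$. By Cauchy--Schwarz,
$$\esp|\Tr[Q\cg]|^2=\nsum_p\mu(p)\Big|\sum_k\Psi(k+p)\Psi(k)Q_{k,k+p}\Big|^2\leq\Tr(Q^\ast Q)\sup_{|p|>\sqrt N}\nsum_{|k|,|k+p|\leq L^2}\Psi(k+p)^2\Psi(k)^2 \ .$$
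By Lemma \ref{lem:count} again, the last sum is at most a constant times
$$\sum_{w\lesssim w_1\leq w_2\lesssim L^4}\frac{w^2}{w_1w_2}\,w_1\Big(1+\frac{w_2}{|p|}\Big)\lesssim\Big(w+\frac{w^2}{|p|}\Big)\log^2N \ ,$$
where $w_1,w_2$ are dyadic.
\end{proof}

The bound on $v$ is the reason why the lowest frequencies were removed from $V$. Consider now a Gaussian matrix whose random part is $\Psi PVP\Psi$, or the $2\times2$ block matrix with this entry in both off-diagonal positions. Its dimension is polynomial in $N$. By Lemma \ref{lem:param}, Theorem \ref{theo:bbvh} with $s=\log N$ holds with a distance
\begin{equation}\label{distance}
O\big(wN^{-1/8}\log^2N\big)\qquad\text{and probability at least }1-e^{-\log^2N} \ .
\end{equation}

\subsection{Linearization}

\begin{proposition}\label{prop:gauss}
Fix $E$, $\eta\in[N/\Lambda,N]$ and an admissible pair $(q,b)$. For large $N$, with probability at least $1-8Ne^{-\log^2N}$, every $u\in\Ran P$ satisfies
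$$|\langle u,B_{q,b}u\rangle|\leq4C_0\Big(\frac\eta N\Big)^{1/2}\Big\{\|u\|^2+\eta^{-2}\|(h-E)u\|^2\Big\} \ .$$
\end{proposition}

\begin{proof}
Set $\rho=2C_0(\eta/N)^{1/2}$, and let $B$ be one of the four self-adjoint operators $\pm\Re B_{q,b}$, $\pm\Im B_{q,b}$. It suffices to show that, with probability at least $1-2Ne^{-\log^2N}$,
\begin{equation}\label{positivity}
1+\rho^{-1}B+\eta^{-2}(h-E)^2>0 \ .
\end{equation}
For $t\in[0,N]$, introduce
$$\ca(t)=\begin{pmatrix}\eta(1+\rho^{-1}B)+t&h-E\\h-E&-\eta\end{pmatrix} \ ,$$
and let $\ca_{\mathrm{free}}(t)$ be the same matrix with $\hf$ in place of $h$. Suppose that (\ref{positivity}) fails. The lowest eigenvalue of its left-hand side is then $-t/\eta$ for some $t\in[0,\eta/\rho]\subset[0,N]$. Taking the Schur complement, we see that $\ca(t)$ is singular. We show that this is unlikely.

\smallskip

\emph{Step 1: a gap in the free model.} Put $F=(\hf-E)/\eta$. By (\ref{free-ineq}),
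$$1+\rho^{-1}B+F^2\geq\tfrac12(1+F^2) \ .$$
If $\ca_{\mathrm{free}}(t)(y_1,y_2)=(f_1,f_2)$, then
$$y_2=Fy_1-f_2/\eta \ ,\qquad \big[\eta(1+\rho^{-1}B+F^2)+t\big]y_1=f_1+Ff_2 \ .$$
Pairing the second equation with $y_1$ gives $\|y_1\|+\|Fy_1\|\lesssim\eta^{-1}(\|f_1\|+\|f_2\|)$. So the self-adjoint operator $\ca_{\mathrm{free}}(t)$ is invertible, and $\|\ca_{\mathrm{free}}(t)^{-1}\|\lesssim\eta^{-1}$.

\smallskip

\emph{Step 2: the gap survives the weight.} Take $w=C_1L$, with $C_1$ a large constant. Let $\Psi$ act on both components, and set
$$\ca_0=\begin{pmatrix}w&\hf-E\\\hf-E&-w\end{pmatrix} \ .$$
If $\hf$ were replaced by $-\Delta$, the eigenvalues of $\Psi\ca_0\Psi$ would be $\pm w\sqrt{w^2+x^2}/(w+|x|)$ with $x=|k|^2-E$. Their moduli are at least $w/\sqrt2$. By Lemma \ref{lem:param}, $\|\Psi(c_L+\ell+\ell^\ast)\Psi\|\leq w/5$ when $C_1$ is large. Hence $\|\Psi^{-1}\ca_0^{-1}\Psi^{-1}\|\leq2/w$.

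The difference $\cy=\ca_{\mathrm{free}}(t)-\ca_0$ has norm $O(w)$, and
$$\ca_{\mathrm{free}}(t)^{-1}=\ca_0^{-1}-\ca_0^{-1}\cy\ca_0^{-1}+\ca_0^{-1}\cy\,\ca_{\mathrm{free}}(t)^{-1}\cy\ca_0^{-1} \ .$$
As $\|\Psi\|\leq1$, it follows that $\|\Psi^{-1}\ca_{\mathrm{free}}(t)^{-1}\Psi^{-1}\|\lesssim\eta^{-1}$. In other words, the spectrum of $\Psi\ca_{\mathrm{free}}(t)\Psi$ is at distance at least $cN/\Lambda$ from the origin.

\smallskip

\emph{Step 3: transfer.} We apply (\ref{distance}) to $\cg=\Psi\ca(t)\Psi$, for every integer $t\in[0,N]$. Since $\kappa\leq\frac1{20}$, we have $LN^{-1/8}\log^2N=o(N/\Lambda)$. So with the required probability, none of these matrices has an eigenvalue in $[-1,1]$. The map $t\mapsto\Psi\ca(t)\Psi$ is $1$-Lipschitz, hence $\ca(t)$ is invertible for every real $t\in[0,N]$. This proves (\ref{positivity}).
\end{proof}

\subsection{Proof of Theorem \ref{main-theo}, point $(i)$}\label{subsec:proof-i}
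Take $\kappa=\frac1{20}$ and $\delta=\theta/160$. Let $(b_j)_{j\geq0}$ be an orthonormal basis of spherical harmonics, with $b_0$ constant and $b_j$ of degree $n_j$. Recall that $\|b_j\|_{L^\infty}\lesssim\lb{n_j}^{1/2}$ and $\|b_j\|_{C^4}\lesssim\lb{n_j}^5$.

We apply Proposition \ref{prop:gauss} to all integers $E\in[N^2,4N^2]$, all dyadic $\eta\in[N/\Lambda,N]$ and all pairs $(q,b_j/\|b_j\|_{C^4})$ with $|q|\leq N$, $n_j\leq N$ and $(q,j)\neq(0,0)$. The number of cases is polynomial in $N$. By the Borel--Cantelli lemma, almost surely all these estimates hold for large dyadic $N$.

Expand
$$a-\bar a=\sum_{(q,j)\neq(0,0)}a_{q,j}\,e^{iq\cdot x}b_j(\omega) \ .$$
Since $\T\times\Sph^2$ has dimension five, Cauchy--Schwarz gives
\begin{equation}\label{coeff}
\sum_{q,j}|a_{q,j}|\,(1+|q|+n_j)^5\lesssim\|a\|_{C^8} \ .
\end{equation}
In particular $\|\Op(a)\|\lesssim\|a\|_{C^8}$. So (\ref{main-bound}) is trivial when $E$ is bounded, or when $\|(H-E)u\|\gtrsim\sqrt E$.

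In the remaining case, choose $N$ with $E\in[N^2,4N^2]$. Let $\eta\leq N$ be the least dyadic number above $\max(N\Lambda^{-\theta/2},\|(H-E)u\|)$. Corollary \ref{cor:exchange} provides $u'\in\Ran P$ with $\|u-u'\|\lesssim N^{-1/3}$ and $\|(h-E')u'\|\lesssim\eta$, where $E'$ is an integer nearest to $E$. Consequently, for $|q|,n_j\leq N$ and $(q,j)\neq(0,0)$,
$$\big|\langle u,\Op(e^{iq\cdot x}b_j)u\rangle\big|\lesssim(\eta/N)^{1/2}\lb{n_j}^5 \ .$$
For the other indices, the left-hand side is at most $\|b_j\|_{L^\infty}\lesssim N^{-1}(1+|q|+n_j)^5$. Summing with (\ref{coeff}), we obtain
$$|\langle u,\Op(a)u\rangle-\bar a|\lesssim(\eta/N)^{1/2}\|a\|_{C^8} \ .$$
This is (\ref{main-bound}), because $\Lambda^{-\theta/4}\lesssim E^{-\delta}$. \qed

\subsection{Proof of Corollary \ref{main-cor}}
The first assertion of $(i)$ is (\ref{main-bound}) with $(H-E)u=0$. For a ball of radius $r$, set $s=E^{-\delta/20}\leq r$. Approximate $\mathbf 1_B$ from above and from below by functions with $C^8$ norm $O((rs)^{-8})$, at $L^1$ distance $O(r^3s)$ from it. The relative error is $O(s+E^{-\delta}r^{-11}s^{-8})=O(s)$.

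\smallskip

For $(ii)$, let $\|a\|_{C^8}=1$ and $B=\Op(a)-\bar a$. Set $f(s)=(2\pi\tau)^{-1/2}\int e^{ist}\varphi(t/\tau)u_t\,dt$. By Plancherel's theorem, the quantity to be estimated is $|\int\langle f(s),Bf(s)\rangle\,ds|$, and
$$\int\|f(s)\|^2ds=1 \ ,\qquad \int\|(H-s)f(s)\|^2ds=\tau^{-2}\|\varphi'\|_{L^2}^2 \ .$$
For $s\geq E/2$, Theorem \ref{main-theo} gives
$$|\langle f(s),Bf(s)\rangle|\lesssim E^{-\delta}\|f(s)\|^2+E^{-1/4}\|(H-s)f(s)\|^{1/2}\|f(s)\|^{3/2} \ .$$
For $s<E/2$ the same bound holds, since then $\|f(s)\|\leq2E^{-1}\|(H-s)f(s)\|$. We integrate in $s$ and use H\"older's inequality. \qed

\subsection{Proof of Theorem \ref{main-theo}, point $(ii)$}\label{subsec:proof-ii}
Take $\kappa\leq\min(\frac\ep2,\frac1{20})$, and let $k\in\Lat^\ast$ with $E=|k|^2\in[N^2,4N^2]$. Define $\Psi$ with $w=L\Lambda$. By Lemma \ref{lem:param}, (\ref{distance}) and the Borel--Cantelli lemma, almost surely, for all large $N$ and all such $k$,
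$$\|\Psi(PVP+c_L)\Psi\|\lesssim w\Lambda^{-1/2} \ .$$
The multiplier $\Psi(-\Delta-E-iw)\Psi$ has an inverse of norm at most $\sqrt2/w$. A Neumann series therefore gives, on $\Ran P$,
$$\|(h-E-iw)^{-1}-(-\Delta-E-iw)^{-1}\|\lesssim w^{-1}\Lambda^{-1/2} \ .$$
The vector $u'=-iw(h-E-iw)^{-1}e_k$ thus satisfies $\|u'-e_k\|\lesssim\Lambda^{-1/2}$, and
$$\|(h-E)u'\|=w\|u'-e_k\|\lesssim N^{1+\ep} \ .$$
We normalize $u'$ and apply the converse part of Corollary \ref{cor:exchange} with $\eta=w$. \qed

\section{Appendix: lattice sums}

We keep the convention (\ref{param}). For $w\geq N$, set $\cs_w=\{k\in\Lat^\ast:\big||k|^2-E\big|\leq w\}$.

\begin{lemma}\label{lem:count}
For $N\leq w_1\leq w_2$ and $q\in\Lat^\ast\setminus\{0\}$,
$$\#\cs_{w_1}\lesssim w_1(N+\sqrt{w_1}) \ ,\qquad \#\{k\in\cs_{w_1}:k+q\in\cs_{w_2}\}\lesssim w_1\Big(1+\frac{w_2}{|q|}\Big) \ .$$
\end{lemma}

\begin{proof}
The fundamental cells attached to the points of $\cs_{w_1}$ lie in a shell $\{y\in\R^3:\big||y|^2-E\big|\leq Cw_1\}$, whose volume is $O(w_1(N+\sqrt{w_1}))$. In the second count we also have $\big|2k\cdot q+|q|^2\big|\leq2w_2$, so the cells lie in a slab of thickness $O(1+w_2/|q|)$. Every planar section of the shell has area $O(w_1)$, and the result follows.
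\end{proof}

\begin{lemma}\label{lem:sums}
Let $\eta\in[N/\Lambda,N]$, and define $\Gamma$, $M_\pm$ by (\ref{def-m}). There is $c>0$ such that for all large $N$:

\smallskip

\noindent
$(a)$ $c\leq\nsum_l|M(l)|^2\leq1-\eta/(2\Gamma)$.

\smallskip

\noindent
$(b)$ For every $k\in\Lat^\ast$,
$$\Big|\nsum_lm\Big(\frac{k-l}L\Big)^2M_\pm(l)-c_L\mp i\frac{\sqrt E}{4\pi}\Big|\lesssim\frac{N^2+|k|^2}L \ .$$

\noindent
$(c)$ For every $q\in\Lat^\ast\setminus\{0\}$, $\nsum_l|M(l+q)|\,|M(l)|\leq1-c$.

\smallskip

\noindent
$(d)$ If $b$ has mean zero and $\sigma,\tau\in\{+,-\}$, then $|\nsum_lb(l)M_\sigma(l)M_\tau(l)|\lesssim N^{-1/3}\|b\|_{C^4}$.
\end{lemma}

\begin{proof}
Let $z$ be the square root of $E+i\Gamma$ with positive imaginary part. Then $z=\sqrt E+O(1)$ and $\Im z\approx1$. The convolution kernel of $M_+$ is
$$G(x)=\sum_{n\in\Lat}\frac{e^{iz|x+n|}}{4\pi|x+n|} \ .$$

$(a)$ We have $\Gamma|M|^2=\Im M_+$. Evaluating the continuous function $\Im G$ at the origin gives
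$$\Gamma\nsum_l|M(l)|^2=\frac{\Re z}{4\pi}+O(1)=\Gamma-\eta+O(1) \ .$$
Since $\eta\to\infty$ and $\Gamma\approx\sqrt E$, both bounds follow.

\smallskip

$(b)$ By conjugation it suffices to treat $M_+$. Write $m(p)^2=\int_{\R^3}Q(x)e^{-ip\cdot x}dx$, where $Q$ is a real radial Schwartz function with integral $1$. The sum in $(b)$ equals
$$\int_{\R^3}L^3Q(Lx)\cos(k\cdot x)G(x)\,dx \ .$$
The terms $n\neq0$ of $G$ contribute $O(1)$. For $n=0$ we use
$$\cos(k\cdot x)e^{iz|x|}=1+iz|x|+O\big((|k|^2+|z|^2)|x|^2\big) \ .$$
With $c_\ast=\int Q(x)(4\pi|x|)^{-1}dx$, the sum is therefore
$$c_\ast L+\frac{iz}{4\pi}+O\Big(1+\frac{|k|^2+|z|^2}L\Big) \ .$$
The same computation with $z=i$ and $k=0$ gives $\nsum_lm(l/L)^2\lb{l}^{-2}=c_\ast L+O(1)$. By (\ref{ab}), $\fa(1,L)$ differs from this sum by $O(1)$. By (\ref{ab}) and (\ref{conv}), $\fb(1,L)=O(\log L)$. Hence
\begin{equation}\label{cl-asymp}
c_L=c_\ast L+O(\log L) \ ,
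\end{equation}
and $(b)$ follows because $\log L\lesssim N^2/L$.

\smallskip

$(c)$ Denote the sum by $I(q)$, and let $R\geq1$. By Lemma \ref{lem:count},
$$\nsum_{l\notin\cs_{RN}}|M(l)|^2\lesssim R^{-1}+N^{-1/2} \ .$$
We use Cauchy--Schwarz when $l$ or $l+q$ lies outside $\cs_{RN}$, and the second count of Lemma \ref{lem:count} otherwise. This gives
$$I(q)\lesssim R^{-1/2}+N^{-1/4}+\frac RN+\frac{R^2}{|q|} \ .$$
Choose first $R$, then $q_0$, large enough. By $(a)$, $I(q)\leq\frac12I(0)$ for all $|q|\geq q_0$ and all large $N$.

Now $D(q)=(2I(0)-2I(q))^{1/2}$ is the $\ell^2$ distance between $|M|$ and its translate by $q$, so $D(jq)\leq jD(q)$. Fix an integer $j$ such that $|jq|\geq q_0$ for every non-zero $q\in\Lat^\ast$. Then $D(q)^2\geq j^{-2}I(0)$, that is $I(q)\leq(1-\frac1{2j^2})I(0)$. We conclude with $I(0)\leq1$.

\smallskip

$(d)$ Let $\|b\|_{C^4}=1$. Let $\phi$ be smooth, supported in $[\frac12,2]$ and equal to $1$ near $1$, and set
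$$f(l)=\phi(|l|/\sqrt E)\,b(l)M_\sigma(l)M_\tau(l) \ ,\qquad l\in\R^3 \ .$$
Inserting $\phi$ changes the sum by $O(N^{-1})$. By Poisson summation, $\nsum_lf(l)=(2\pi)^{-3}\sum_{n\in\Lat}\widehat f(n)$, and $\widehat f(0)=0$ since $b$ has mean zero. On the support of $f$, its derivatives of order at most four are $O(|M|^2)$, and $\int_{\R^3}|M|^2\lesssim1$. Hence $|\widehat f(n)|\lesssim|n|^{-4}$. On the other hand, stationary phase on the sphere gives $|\int_{\Sph^2}b(\omega)e^{-ir\omega\cdot n}d\omega|\lesssim(r|n|)^{-1}$, so that $|\widehat f(n)|\lesssim(N|n|)^{-1}$. We use the latter bound for $0<|n|\leq N^{1/3}$ and the former for $|n|>N^{1/3}$. Each part contributes $O(N^{-1/3})$.
\end{proof}

\end{document}
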